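\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\BS}{\mathbf{S}}
\newcommand{\BK}{\mathbf{K}}
\newcommand{\BT}{\mathbf{T}}
\newcommand{\BM}{\mathbf{M}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Xcal}{\mathcal{X}}
\newcommand{\eps}{\epsilon}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{A necessary and sufficient condition for $L^2$ solvability of the elasto-static transmission problem on Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
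\maketitle

\begin{abstract}
Escauriaza and Seo proved in 1993 that the transmission problem for two isotropic elastic materials is solvable by $L^2$ layer potentials on every Lipschitz domain, provided that the two Lam\'e constants jump in the same direction. We show that an ordering hypothesis cannot be dispensed with, and we find the sharp one. In two and three dimensions, $L^2$ solvability holds on all Lipschitz domains if and only if the bulk and shear moduli do not jump in opposite directions. If they do, however slightly, then there is $q<2$ such that, on a typical interface with a large Lipschitz constant, the boundary data of the finite energy solution fail to be in $L^q$ for every nonzero uniform loading. The proof uses the Hilbert transform to compute the response of a corrugated interface, and a Perron-Frobenius argument to show that repeated corrugation amplifies the strain.
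\end{abstract}

\tableofcontents

\section{Introduction}

The field generated by an inclusion in a homogeneous medium is commonly represented by single layer potentials, whose densities solve integral equations involving the Neumann-Poincar\'e (NP) operator. How these equations are solved depends on the smoothness of the inclusion. On a smooth boundary one may freeze the tangent plane, at the cost of a compact error. On a Lipschitz boundary the error is not compact, and one relies on Rellich identities. For two isotropic conductors these give $L^2$ solvability for all positive conductivities \cite{EFV}. For two isotropic elastic materials with Lam\'e constants $(\lambda_\pm,\mu_\pm)$, Escauriaza and Seo \cite{ES} obtained $L^2$ solvability under the hypothesis
\begin{equation}\label{ES}
(\lambda_+-\lambda_-)(\mu_+-\mu_-)\ge 0 .
\end{equation}
Their theorem underlies the theory of elastic moment tensors, and \eqref{ES} has become a standing assumption there (see \cite{ACKLMZ, AK, AKNT}). Monotonicity assumptions of the same kind appear in the variational regularity theory \cite{Knees, Savare}. However, finite energy solutions exist without any ordering, and they are smooth up to the interface if the interface is smooth. As far as we know, it has remained open whether the Lipschitz theory needs an ordering at all.

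This paper has two aims. One is to show that it does. The other is to determine exactly which pairs of materials admit an $L^2$ theory on all Lipschitz domains.

We need some notation to state the results. Throughout, $d=2$ or $3$, and $\Omega\subset\R^d$ is a bounded Lipschitz domain with connected boundary and outward unit normal $n$. The index $-$ refers to $\Omega$ and $+$ to its exterior. We assume that the shear moduli $\mu_\pm$ and the bulk moduli $K_\pm:=\lambda_\pm+2\mu_\pm/d$ are positive. Let $\M$ be the space of real symmetric $d\times d$ matrices, let $e(u)$ be the symmetric part of $\nabla u=(\p_ju_i)$, and put
$$
\C_\pm E:=\lambda_\pm(\operatorname{tr}E)I+2\mu_\pm E,\qquad [\C]:=\C_+-\C_-,\qquad \C_\Omega:=\C_-\chi_\Omega+\C_+\chi_{\R^d\setminus\Omega}.
$$
A \emph{loading} is a polynomial vector field $h$ with $\dv\C_+e(h)=0$. It is \emph{uniform} if $h(x)=Ex$ with $E\in\M$. By Korn's inequality, the problem
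\begin{equation}\label{main}
\dv \C_\Omega e(u)=0\quad\text{in }\R^d,\qquad \nabla(u-h)\in L^2(\R^d),
\end{equation}
has a solution, unique up to constants. Let $\BS_\pm$ be the single layer potentials of the two materials and $\BK^*_\pm$ their NP operators. The ansatz
\begin{equation}\label{ansatz}
u=\BS_-[\varphi]\ \text{ in }\Omega,\qquad u=h+\BS_+[\psi]\ \text{ in }\R^d\setminus\overline\Omega
\end{equation}
leads to the equation $\BT(\varphi,\psi)=(h,\C_+e(h)n)$, where
\begin{equation}\label{Tdef}
\BT(\varphi,\psi):=\Big(\BS_-[\varphi]-\BS_+[\psi],\ \big(-\tfrac12I+\BK_-^*\big)[\varphi]-\big(\tfrac12I+\BK_+^*\big)[\psi]\Big).
\end{equation}
We regard $\BT$ as an operator from $L^2(\p\Omega)^d\times L^2(\p\Omega)^d$ into $H^1(\p\Omega)^d\times L^2(\p\Omega)^d$. This is the operator studied in \cite{ES}.

We prove (Theorem \ref{thm:iff}) that $\BT$ is a Fredholm operator on every Lipschitz domain if and only if
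\begin{equation}\label{ordered}
(K_+-K_-)(\mu_+-\mu_-)\ge0,
\end{equation}
that is, if and only if $[\C]$ is semi-definite. This condition is weaker than \eqref{ES}. Its sufficiency is obtained by the method of \cite{ES}, with additional arguments when equality holds. The main result is its necessity. If \eqref{ordered} fails, we find $q<2$ and Lipschitz domains on which the pair formed by the tangential gradient and the traction of the solution to \eqref{main} is not in $L^q(\p\Omega)$, for any loading other than a rigid motion. Such interfaces are typical, in the sense of Baire, among graphs with a large Lipschitz constant, and the failure occurs on every open piece of the graph (Theorem \ref{thm:generic}). The two materials may be arbitrarily close to each other. The exponent $q$ and the Lipschitz constant depend on the materials, and we do not estimate them.

Our computation for a flat interface parallels a result of Ando, Ji, Kang, Kim and Yu \cite{AJKKY}. They showed that on a smooth curve the elastic NP operator is a constant matrix times the Hilbert transform, up to a compact operator, so that its essential spectrum consists of the two numbers
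\begin{equation}\label{k0}
\pm k_0,\qquad k_0=\frac{\mu}{2(\lambda+2\mu)}
\end{equation}
(see \cite{AKM} for three dimensions). On a line the compact part is absent, and the transmission problem splits into one problem for positive frequencies and another for negative frequencies. As a result, a corrugation with slope $\eps\cos x$ changes the strain on the interface by a term in phase with the slope and by a conjugate term proportional to $\sin x$. We superpose corrugations on widely separated scales. Quadratic averages of the strain then evolve according to an elliptic system on the hemisphere of normals, and this system preserves positive semi-definiteness. The Rellich identity provides a Dirichlet eigenfunction with eigenvalue $0$, which is indefinite exactly when \eqref{ordered} fails. The conjugate term makes the system irreducible. So the principal eigenvalue is positive in this case, and the strain grows geometrically with the number of scales.

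Several ingredients are borrowed. The first order analysis of wavy elastic interfaces is classical (see \cite{Gao}). Accumulating oscillations over many scales is the mechanism behind the singular elliptic measures of \cite{CFK, MM}. Oscillating Lipschitz graphs were used in \cite{CS} to disprove coercivity, up to compact operators, of the double layer equations for the Laplacian. The maximum principle we use for matrix-valued functions follows Hamilton \cite{Ham}.

\section{The transmission problem for ordered materials}

\subsection{Layer potentials and the interface form}

We use the following facts about the layer potentials of one material, for which we refer to \cite{DKV} and \cite{AK}. The non-tangential maximal function of $\nabla\BS[\varphi]$ is bounded in $L^2(\p\Omega)$ by $C\|\varphi\|_{L^2}$, and non-tangential limits exist almost everywhere. The exterior and interior tractions of $\BS[\varphi]$ are $(\pm\frac12I+\BK^*)[\varphi]$. The operators $\pm\frac12I+\BK^*$ on $L^2$ and $\BS:L^2\to H^1$ are Fredholm of index zero. The last one is invertible if $d=3$. If $d=2$, it becomes invertible once $\Omega$ is shrunk sufficiently, and a dilation changes it only by a scale factor and an operator of finite rank.

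Given a unit vector $n$ and $E\in\M$, there is a unique vector $a$ such that $E^-:=E$ and $E^+:=E+\frac12(a\otimes n+n\otimes a)$ satisfy $(\C_+E^+)n=(\C_-E^-)n$. These are the strains of a piecewise linear solution with a flat interface. The map $E^-\mapsto E^+$ is a linear bijection of $\M$, since the roles of the materials can be exchanged. We define the quadratic form
\begin{equation}\label{Hdef}
H(n)[E]:=[\C]E^+:E^- .
\end{equation}
It is the jump of Eshelby's energy-momentum tensor \cite{Esh}, as the next lemma recalls. Jumps are always taken as $+$ minus $-$.

\begin{lemma}\label{lem:jump}
Let $F^\pm$ be matrices with $[F]=a\otimes n$, let $E^\pm$ be their symmetric parts, and put $\sigma^\pm=\C_\pm E^\pm$, $\BM^\pm=\frac12(\sigma^\pm:E^\pm)I-(F^\pm)^T\sigma^\pm$ and $H=[\C]E^+:E^-$. Then, up to errors bounded by $C|[\sigma]n|(|F^+|+|F^-|)$,
\begin{gather}
[\BM]n=\tfrac12Hn, \label{Mjump}\\
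H=[\C]E^+:E^++\C_-[E]:[E]=[\C]E^-:E^--\C_+[E]:[E]. \label{Hsign}
\end{gather}
In particular, if \eqref{ordered} fails, then $H(n)$ takes both signs for every $n$.
\end{lemma}

\begin{proof}
Up to such errors, $[F^T\sigma]n=\frac12\big((\sigma^++\sigma^-):[E]\big)n$, which gives \eqref{Mjump}. To obtain \eqref{Hsign}, we use $[\sigma]:[E]=a\cdot[\sigma]n$ and $[\sigma]=[\C]E^++\C_-[E]=[\C]E^-+\C_+[E]$. The last assertion follows since either one of $E^\pm$ can be prescribed.
\end{proof}

The tensor $\BM$ formed with $F=\nabla u$ is divergence free wherever $u$ solves the Lam\'e system.

\subsection{Solvability in $L^2$}

We write $A\lesssim B$ if $A\le CB$ for some constant $C$.

\begin{theorem}\label{thm:ordered}
If \eqref{ordered} holds, then $\BT$ is Fredholm of index zero. It is invertible if $\BS_\pm$ are invertible.
\end{theorem}

\begin{proof}
After a dilation we may assume that $\BS_+$ is invertible. Let $\|\cdot\|$ be the norm of $L^2(\p\Omega)$. We first show that
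\begin{equation}\label{apriori}
Z:=\|\varphi\|+\|\psi\|\lesssim Z_0:=\|\BT(\varphi,\psi)\|_{H^1\times L^2}+\|\varphi\|_{H^{-1/2}}+\|\psi\|_{H^{-1/2}} .
\end{equation}
By modifying $\psi$ we may assume that $\BT(\varphi,\psi)=(0,G)$. Let $u$ be given by \eqref{ansatz} with $h=0$, and let $F^\pm$ be the boundary values of $\nabla u$. Then $[F]=a\otimes n$ and $[\sigma]n=-G$. We have $Z_0\lesssim Z$, and the Fredholm property of $\pm\frac12I+\BK^*$ gives $Z\lesssim\|E^+\|+\|E^-\|+Z_0$. So it is enough to prove
\begin{equation}\label{goal}
\|E^\pm\|^2\lesssim Z_0^{1/2}Z^{3/2}.
\end{equation}

Choose $z\in C_c^\infty(\R^d)^d$ with $z\cdot n\ge c>0$ on $\p\Omega$. The divergence theorem yields
\begin{equation}\label{rellich}
\Big|\int_{\p\Omega}z\cdot\BM^\pm n\Big|\lesssim\int_{\operatorname{supp}z}|\nabla u|^2\lesssim Z_0^2 .
\end{equation}
We take the difference of the two integrals and apply Lemma \ref{lem:jump}. Since $[\C]$ is semi-definite and $|a|\lesssim|[E]|$, we obtain
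\begin{equation}\label{small}
\|[F]\|^2+\|[\C]E^\pm\|^2\lesssim Z_0Z .
\end{equation}
This proves \eqref{goal} if $[\C]$ is definite.

For the remaining cases let $R$ be the skew part of $\nabla u$ and $P=\frac{\lambda+2\mu}{2\mu}\dv u$. In each material the Lam\'e system reads $\dv(PI+R)=0$. Together with $\p_kR_{ij}+\p_iR_{jk}+\p_jR_{ki}=0$, it gives a second conservation law (cf. \cite{Olver}):
\begin{equation}\label{second}
\dv\big(P^2I+2PR+2R^2+\tfrac12|R|^2I\big)=0 .
\end{equation}

Suppose that $K_+=K_-=K$ and $\mu_+\ne\mu_-$. By \eqref{small}, both $F^\pm$ equal $\theta I+R^-$, with $\theta=\frac1d\operatorname{tr}F^-$, up to errors of norm $O((Z_0Z)^{1/2})$. For this matrix, $\BM=dK\theta\big((\frac d2-1)\theta I+R^-\big)$ and $P^\pm=\rho_\pm\theta$, where $\rho_\pm=\frac{dK}{2\mu_\pm}+d-1$. Put $I_1=\int\theta^2z\cdot n$ and $I_2=\int\theta\, z\cdot R^-n$. Then \eqref{rellich} and its analogue for \eqref{second} show that, up to $O(Z_0^{1/2}Z^{3/2})$,
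$$
(d-2)I_1+2I_2=0,\qquad \rho_\pm^2I_1+2\rho_\pm I_2+I_3=0,
$$
where $I_3$ does not depend on the sign. As $\rho_+\ne\rho_-$, we get $(\rho_++\rho_--d+2)I_1=0$ with the same error, and \eqref{goal} follows.

Suppose that $\mu_+=\mu_-=\mu$. Then $\dv\C_+e(u)=-G\,dS+[\lambda]\nabla(\chi_\Omega\dv u)$ in $\R^d$. With $N$ denoting the Newtonian potential, Liouville's theorem gives
$$
u=-\BS_+[G]+c\,\nabla N[\chi_\Omega P]+\text{const.},
$$
where $c=0$ if $[\lambda]=0$. In that case we are done, so let $[\lambda]\ne0$. The formula shows that $\|R^-\|\lesssim\|G\|$. Hence $g:=(P^-I+R^-)n$ satisfies $\|g\|^2\lesssim Z_0Z$ by \eqref{small}. Since $g\,dS=-\dv(\chi_\Omega(PI+R))$, we have
$$
\BS_\pm[g]=-\frac1{\lambda_\pm+2\mu}\nabla N[\chi_\Omega P]-\frac1\mu\dv N[\chi_\Omega R].
$$
So $\nabla N[\chi_\Omega P]$ is a multiple of $\BS_+[g]-\BS_-[g]$, and $\|F^\pm\|\lesssim\|G\|+\|g\|$. This proves \eqref{goal} in all cases.

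By \eqref{apriori}, $\BT$ is semi-Fredholm. This remains true as $\C_-$ moves along the segment to $\C_+$. At the end point,
$$
\BT(\varphi,\psi)=\big(\BS_+[\varphi-\psi],\ (-\tfrac12I+\BK_+^*)[\varphi-\psi]-\psi\big)
$$
has index zero. So the index is always zero.

Finally, if $\BT(\varphi,\psi)=(h,\C_+e(h)n)$ for a loading $h$, then integration of the second component gives $\int\psi=0$. Thus \eqref{ansatz} solves \eqref{main}, and $u-h\to0$ at infinity. For $h=0$ we obtain $u=0$, so $\BT$ is injective if $\BS_\pm$ are.
\end{proof}

\section{Response of a corrugated interface}

In this section we assume that \eqref{ordered} fails. In particular, $\mu_+\ne\mu_-$ and $[\C]$ is invertible.

\subsection{The cell problem}\label{sec:cell}

Let $k,n$ be orthonormal vectors, completed by a third one $j$ if $d=3$, and let $x,y$ be the coordinates along $k,n$. Given $E\in\M$, let $u^0$ be a piecewise linear solution with strains $E^\pm$ in $\{\pm y>0\}$. Let $f$ be a smooth $2\pi$-periodic function, and let $\C_f=\C_\pm$ in $\{\pm(y-f(x))>0\}$. The cell problem is
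\begin{equation}\label{cell}
\dv\C_fe(u^0+w)=0,\qquad w=w(x,y)\ \text{$2\pi$-periodic in $x$},\quad \nabla w\in L^2((0,2\pi)\times\R).
\end{equation}
Functions with compact support in $y$ are dense in this class for the norm $\|\nabla w\|_{L^2}$, and they satisfy $\|\nabla w\|_{L^2}^2\le2\|e(w)\|_{L^2}^2$. Since $(\C_f-\C_0)e(u^0)$ is square integrable over a period, there is a solution, unique up to constants. It is smooth on each side up to the interface \cite[Theorem 4.20]{McL}, and $\nabla w\to0$ as $|y|\to\infty$.

We denote by $U_f(x)E$ the limit of $e(u^0+w)$ at $(x,f(x))$ from below, and by $n_f=(n-f'k)/\sqrt{1+f'^2}$ the normal. Flattening the interface gives a uniquely solvable problem, in fixed spaces of piecewise Sobolev functions, whose coefficients depend analytically on $f$. So $f\mapsto U_f$ is analytic from a neighborhood of $0$ in $C^m$, $m$ large, into the continuous functions. By translation invariance,
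\begin{equation}\label{Uexp}
U_{\eps\sin}(x)=I+\eps(A\cos x+B\sin x)+\eps^2U_2(x)+O(\eps^3),
\end{equation}
where $A,B,U_2(x)$ are operators on $\M$. By isotropy they depend smoothly on $(n,k)$.

Let $Q(n)$ be a quadratic form on $\M$ depending smoothly on $n\in S^{d-1}$. We identify forms with symmetric operators, and put
$$
\Fcal(f)[E]:=\frac1{2\pi}\int_0^{2\pi}Q(n_f)[U_fE]\sqrt{1+f'^2}\,dx .
$$
A prime on a function of $n$ denotes the derivative along $\theta\mapsto n\cos\theta-k\sin\theta$. With $D:=\frac12I+\frac2\pi\int_0^{2\pi}U_2\,dx$, define
\begin{equation}\label{Gk}
\Gcal_kQ:=Q''+2(A^TQ'+Q'A)+2A^TQA+2B^TQB+D^TQ+QD,
\end{equation}
and let $\Gcal Q(n)$ be the mean of $\Gcal_kQ(n)$ over the unit vectors $k\perp n$. Thus $\Gcal$ is $(d-1)^{-1}$ times the Laplacian of the sphere, plus lower order terms with smooth coefficients.

\begin{lemma}\label{lem:G}
The following hold.
\begin{itemize}
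\item[\rm(i)] If $f=\eps\sin x+O(\eps^2)$ in $C^m$, then $\Fcal(f)=Q(n)+\frac{\eps^2}4\Gcal_kQ(n)+O(\eps^3)$.
\item[\rm(ii)] If $Q\ge0$ near $n$ and $Q(n)[E]=0$, then $\Gcal Q(n)[E]\ge0$.
\item[\rm(iii)] $\Gcal(n_dH)=0$, where $n_d$ is the last Cartesian component of $n$.
\end{itemize}\end{lemma}

\begin{proof}
For $f=\eps\sin x$, (i) follows by inserting \eqref{Uexp}. The functional $\Fcal$ does not change when $f$ is translated or a constant is added to it. So its differential at $0$ vanishes, and the term $O(\eps^2)$ in $f$ contributes only $O(\eps^3)$. Assertion (ii) is a consequence of (i).

To prove (iii), we integrate $\dv\BM=0$ over one period on each side of the interface. The lateral terms cancel, and the terms at $y=\pm\infty$ are those of $u^0$. By \eqref{Mjump},
$$
\frac1{2\pi}\int_0^{2\pi}H(n_f)[U_fE]\,n_f\sqrt{1+f'^2}\,dx=H(n)[E]\,n .
$$
The last component of this identity says that $\Fcal(f)=\Fcal(0)$ for $Q=n_dH$.
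\end{proof}

\subsection{The first order response}

We now write down $A$ and $B$. The derivation is given in Appendix \ref{app:A}. With $\sigma=\C_-E$, the numbers
$$
\tau=E_{kk},\quad t=\sigma_{nn},\quad s=\sigma_{kn},\qquad\text{and, if }d=3,\quad \tau_0=E_{jj},\quad\tau_3=2E_{kj},\quad s_3=\sigma_{jn},
$$
are linear coordinates on $\M$. They take the same values for $E^+$ and $\C_+E^+$. Put
\begin{equation}\label{constants}
m_\pm=\frac1{2\mu_\pm},\quad \kappa_\pm=\frac{\lambda_\pm+3\mu_\pm}{\lambda_\pm+\mu_\pm},\quad c_\pm=\frac{(1+\kappa_\pm)m_\pm}{m_\mp+\kappa_\pm m_\pm},\quad \beta_\pm=c_\pm\mu_\pm(E^\pm_{kk}-E^\pm_{nn}).
\end{equation}
The numbers $c_\pm$ are positive, and $c_+-1$ and $c_--1$ have opposite signs.

\begin{lemma}\label{lem:response}
Let $f=\eps\sin x$, and take the coordinates of $U_f(x)E$ with respect to the tangent and the normal of the interface at $x$. Their derivatives at $\eps=0$ are
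\begin{equation}\label{response}
\begin{split}
\dot\tau&=(m_-c_++m_+c_-)s\cos x+(m_-\beta_+-m_+\beta_-)\sin x,\\
\dot t&=-(c_++c_-)s\cos x+(\beta_--\beta_+)\sin x,\\
\dot s&=-(\beta_++\beta_-)\cos x+(c_+-c_-)s\sin x,
\end{split}
\end{equation}
and, if $d=3$, $\dot\tau_0=0$ and
\begin{equation}\label{antiplane}
\dot\tau_3=\frac{2s_3\cos x+[\mu]\tau_3\sin x}{\mu_++\mu_-},\qquad
\dot s_3=-\frac{2\mu_+\mu_-\tau_3\cos x+[\mu]s_3\sin x}{\mu_++\mu_-}.
\end{equation}
\end{lemma}

We write these formulas as $\hat A\cos x+\hat B\sin x$. The matrices $\hat A$ and $\hat B$ do not depend on the frame. If $v(\theta)\in\M$ is given along a great circle and $\hat v(\theta)$ are its coordinates in the moving frame, then $v'-Av$ and $Bv$ have the coordinates $\hat v'-\hat A\hat v$ and $\hat B\hat v$.

Let us record three consequences. First,
\begin{equation}\label{neutral}
\beta_+=\beta_-=0\quad\Longleftrightarrow\quad([\C]E)_{kk}=([\C]E)_{nn}=0 .
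\end{equation}
Indeed, $([\C]E)_{nn}=0$ means that $E^+_{nn}=E^-_{nn}$, and $([\C]E)_{kk}-([\C]E)_{nn}=2[\mu](E_{kk}-E_{nn})$.

Second, let $V_\pm$ be the vector with $(\tau,t)=(m_\mp,-1)$ and $V_0$ the vector with $s=1$, all other coordinates being zero. These three vectors span the plane strains, namely, the span of $k\otimes k$, $n\otimes n$ and $k\otimes n+n\otimes k$. For $v$ diagonal in the frame we have
\begin{equation}\label{ABv}
\hat Av=-(\beta_++\beta_-)(v)V_0,\qquad \hat Bv=\beta_+(v)V_+-\beta_-(v)V_-,\qquad \hat AV_0=c_+V_++c_-V_- .
\end{equation}

Third, for plane strains Hooke's law gives
$$
\beta_\pm=\frac{2\tau+(m_++m_-)t}{m_\mp+\kappa_\pm m_\pm}-t,
$$
so that
\begin{equation}\label{betaV}
\beta_\pm(V_\pm)=2-c_\pm,\qquad \beta_\pm(V_\mp)=c_\pm .
\end{equation}

\begin{lemma}\label{lem:irr}
Let $W(n)\subset\M$ be a smooth vector bundle over a nonempty open subset of $S^{d-1}$. Suppose that $v'-Av$ and $Bv$ belong to $W(n)$ for every local section $v$, every $n$ and every $k$. Then $W=0$ or $W=\M$.
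\end{lemma}

\begin{proof}
We begin with the following claim. Suppose that a subspace is invariant under $\hat A$ and $\hat B$, and contains either $V_0$ or a diagonal vector $v$ with $(\beta_+(v),\beta_-(v))\neq0$. Then it contains all plane strains.

In fact, if $(\beta_++\beta_-)(v)\ne0$, then $\hat Av$ is a nonzero multiple of $V_0$. Otherwise $\hat Bv=\beta_+(v)(V_++V_-)$, and $\hat A\hat Bv=-4\beta_+(v)V_0\neq0$ by \eqref{betaV}. So the subspace contains $V_0$, $\hat AV_0$ and
$$
\hat B\hat AV_0=c_+(2-c_++c_-)V_+-c_-(2+c_+-c_-)V_- .
$$
The determinant of the last two vectors in the basis $V_\pm$ is $-4c_+c_-\ne0$. This proves the claim, and it also shows that $\hat B$ is not a scalar.

Let $d=2$. In the moving frame we have $W(\theta)=e^{\theta\hat A}W(0)$. If $\dim W=1$, then the lines $W(\theta)$ lie in one eigenspace of $\hat B$, which therefore contains a nonzero $\hat A$-invariant subspace. The reflection $s\mapsto-s$ commutes with $\hat B$ and anti-commutes with $\hat A$. So the largest such subspace is invariant under $\hat A$, $\hat B$ and the reflection. It is proper since $\hat B$ is not a scalar. If $\dim W=2$, we apply the same argument to the annihilator of $W$ and the transposed matrices, and take the annihilator again. In both cases we obtain a proper nonzero subspace invariant under the three maps. It contains $V_0$ or a nonzero diagonal vector. This contradicts the claim, because of \eqref{neutral} and the invertibility of $[\C]$.

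Let $d=3$. By Lemma \ref{lem:response} and \eqref{neutral}, the kernel of $B$ is the line spanned by $[\C]^{-1}(j\otimes j)$, and hence the range of $B$ is the hyperplane $E_{jj}=0$. So the adjugate of $B$, which is a polynomial in $B$, is a nonzero multiple of
$$
E\mapsto E_{jj}\,[\C]^{-1}(j\otimes j).
$$
Thus this map preserves $W(n)$ for every unit vector $j\perp n$.

Suppose that for some $n$ there is an element of $W(n)$ whose restriction to $n^\perp$ is a nonzero form. The same is then true for all nearby $n$. For such $n$, the space $W(n)$ contains $[\C]^{-1}(j\otimes j)$ for all but finitely many unit vectors $j\perp n$, hence for all of them. Along an arc with direction $k$, the section $[\C]^{-1}(k\otimes k)$ has constant coordinates in the moving frame. It is diagonal, and $(\beta_+,\beta_-)\ne0$ by \eqref{neutral}. The sections with constant coordinates form a subspace invariant under $\hat A$ and $\hat B$. By the claim, $W(n)$ contains the plane strains for every $k$, and these span $\M$.

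Otherwise $\tau=0$ for all sections and all frames. Applying this to $\hat v'-\hat A\hat v$ we obtain $s=0$ for all sections. Applying $s=0$ to $\hat v'-\hat A\hat v$ and $\tau=0$ to $\hat B\hat v$, we obtain $\beta_++\beta_-=0$ and $m_-\beta_+-m_+\beta_-=0$. So $\beta_\pm=0$. Therefore the $kk$, $nn$ and $kn$ entries of $[\C]v$ vanish for every $k$, and $v=0$.
\end{proof}

\subsection{The principal eigenvalue}

Let $S_+$ be the closed hemisphere $\{n_d\ge0\}$.

\begin{lemma}\label{lem:hopf}
Let $Q\ge0$ be smooth on $S_+$ and not identically zero. If $\Gcal Q=\Lambda Q$ for a real number $\Lambda$, then $Q\ge c\,n_dI$ for some $c>0$.
\end{lemma}

\begin{proof}
Let $\ell(n)\ge0$ be the smallest eigenvalue of $Q(n)$. If a smooth function $\phi$ touches $\ell$ from below at an interior point, then Lemma \ref{lem:G} (ii) applies to $Q-\phi I$ and gives $\Delta\phi\le C(|\nabla\phi|+|\phi|)$ at that point. The barrier proofs of the strong maximum principle and of Hopf's lemma use only this property. So either $\ell\ge c\,n_d$ or $\ell\equiv0$.

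Suppose that $\ell\equiv0$. On the open set where the rank of $Q$ is maximal, $W=\ker Q$ is a proper nonzero smooth bundle. For a section $v$ we have $Q'v=-Qv'$ and $Q''[v]=2Q[v']$. It follows from \eqref{Gk} that
$$
\Gcal_kQ[v]=2Q[v'-Av]+2Q[Bv].
$$
The mean of these nonnegative numbers over $k$ is $\Lambda Q[v]=0$. So $v'-Av$ and $Bv$ belong to $W$ for every $k$, contrary to Lemma \ref{lem:irr}.
\end{proof}

\begin{prop}\label{prop:sub}
There are $\nu\in(0,1)$ and a smooth positive definite form $R(n)$ on $S_+$ such that $\Gcal((n_d-\nu)R)$ is positive definite everywhere on $S_+$.
\end{prop}

\begin{proof}
Fix $\Lambda_0>\max|\Gcal I|$, and consider $(\Lambda_0-\Gcal)Q=F$ in $S_+$ with $Q=0$ on $\p S_+$. For smooth solutions, $F\ge0$ implies $Q\ge0$. Indeed, suppose that the minimum of $Q(n)[E]$ over $n$ and unit $E$ is $-b<0$. It is attained at an interior point, where Lemma \ref{lem:G} (ii) gives
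$$
0\le\Gcal(Q+bI)[E]\le-b\Lambda_0+b\max|\Gcal I|<0,
$$
a contradiction. In particular the solution is unique. Since $\Gcal$ is a lower order perturbation of a multiple of the Laplacian, the Fredholm alternative and the $W^{2,r}$ estimates show that $(\Lambda_0-\Gcal)^{-1}$ is a compact operator on the continuous forms on $S_+$. By approximation it preserves the cone of positive semi-definite forms, and this cone has nonempty interior.

By Lemma \ref{lem:G} (iii), $n_dH$ is an eigenfunction of this operator with eigenvalue $1/\Lambda_0$. So its spectral radius is at least $1/\Lambda_0$. The Krein-Rutman theorem \cite[Theorem 19.2]{Dei} states that the spectral radius of a compact operator preserving a total cone, if positive, is an eigenvalue with an eigenvector in the cone. We thus obtain a smooth $Q\ge0$, $Q\not\equiv0$, with
$$
\Gcal Q=\Lambda Q,\qquad \Lambda\ge0,\qquad Q=0\ \text{ on }\p S_+ .
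$$
By Lemma \ref{lem:hopf}, $Q=n_dR_0$ with $R_0$ smooth and positive definite on $S_+$.

Suppose that $\Lambda=0$. Since $H$ takes both signs, there is a largest $b$ with $Q-b\,n_dH\ge0$, and this form is not identically zero. It is annihilated by $\Gcal$, so it is bounded below by $c\,n_dI$ according to Lemma \ref{lem:hopf}. Then $b$ can be increased, which is absurd. Hence $\Lambda>0$.

The form $\Gcal(n_d^2I)$ is positive definite on $\p S_+$, where it equals $\frac2{d-1}I$. So, for small $\eta>0$ and $R=R_0+\eta n_dI$, the form $\Gcal(n_dR)=\Lambda Q+\eta\Gcal(n_d^2I)$ is positive definite on all of $S_+$. The same is true of $\Gcal((n_d-\nu)R)$ for small $\nu>0$.
\end{proof}

\section{Failure of $L^2$ solvability}

We continue to assume that \eqref{ordered} fails, except in Theorem \ref{thm:iff}.

\subsection{Amplification with bounded slopes}

We write points as $(x',x_d)$, and let $n(p)=(-p,1)/\sqrt{1+|p|^2}$ be the normal to a graph with slope $p\in\R^{d-1}$. Put $L_0=\sqrt{\nu^{-2}-1}$, so that $n_d(p)>\nu$ exactly when $|p|<L_0$.

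Let $\omega\in\R^{d-1}$ be a unit vector, and consider the interface
\begin{equation}\label{model}
x_d=p\cdot x'+a\sin(\omega\cdot x').
\end{equation}
Write $(\omega,0)=\omega_Tk+\omega_nn$, where $n=n(p)$, $\omega_T>0$, and $k=k(p,\omega)\perp n$ is a unit vector. In the coordinates along $k$ and $n$, multiplied by $\omega_T$, the interface is $y=an_d\omega_T\sin(x+\omega_ny/\omega_T)$. For $|p|\le L_0+1$ and small $a$, it is the graph of a $2\pi$-periodic function
\begin{equation}\label{profile}
f(x)=a\,n_d\,\omega_T\sin x+O(a^2),
\end{equation}
which depends smoothly on $(p,a)$. Let $U(p,a,\omega;\vartheta)$ be the operator $U_f$ at the points where $\omega\cdot x'=\vartheta$. For $a=0$ it is the identity, whatever $p$ is.

For $1<q\le2$, let $\mathcal C_q$ be the class of continuous functions $\Theta(p,E)\ge0$ which are convex and homogeneous of degree $q$ in $E$. We call $(\omega,a)$ \emph{admissible} if $a\in C_c^\infty(\{|p|<L_0+1\})$ satisfies $|a|\le1$ and is small enough for the above description to hold. We then define
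$$
\Mcal_{\omega,a}\Theta(p,E):=\frac1{2\pi}\int_0^{2\pi}\Theta\big(p+a(p)\omega\cos\vartheta,\ U(p,a(p),\omega;\vartheta)E\big)\,d\vartheta .
$$
This operator is linear and order preserving, and it maps $\mathcal C_q$ into itself.

\begin{prop}\label{prop:amplify}
There are $q\in(1,2)$, $\rho>1$, $\Psi\in\mathcal C_q$ and admissible pairs $(\omega_i,a_i)$, $i=1,\dots,J$, such that $\Mcal:=\Mcal_{\omega_1,a_1}\cdots\Mcal_{\omega_J,a_J}$ satisfies
$$
\Mcal\Psi\ge\rho\Psi,
$$
and $\Psi(p,E)>0$ whenever $|p|<L_0$ and $E\ne0$.
\end{prop}

\begin{proof}
Let $Q=(n_d-\nu)R$ be the form in Proposition \ref{prop:sub}, and put $\Phi(p,E)=Q(n(p))[E]/n_d(p)$. Since $dx'=n_d\,dS$ on a graph, $\Mcal_{\omega,a}\Phi=\Fcal(f)/n_d$, with $f$ as in \eqref{profile}. By Lemma \ref{lem:G} (i),
\begin{equation}\label{Mexp}
\Mcal_{\omega,a}\Phi=\Phi+\tfrac14a^2n_d\,\omega_T^2\,\Gcal_{k(p,\omega)}Q[E]+O(|a|^3)|E|^2 .
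\end{equation}
The map $\omega\mapsto k(p,\omega)$ is a diffeomorphism onto the unit sphere of $n^\perp$. So $\Gcal Q$ is an integral of $\Gcal_{k(p,\omega)}Q$ over $\omega$, with a smooth positive weight. Approximating it by a Riemann sum, we find $\omega_1,\dots,\omega_J$ and smooth positive functions $w_i(p)$ such that $\sum_iw_i\,\Gcal_{k(p,\omega_i)}Q$ is positive definite for $|p|\le L_0$.

Take $a_i=\eps\alpha_i$, where $\alpha_i\in C_c^\infty(\{|p|<L_0+1\})$ and $\frac14\alpha_i^2n_d\,\omega_{i,T}^2=w_i$ for $|p|\le L_0$. Each $\Mcal_{\omega_i,a_i}$ preserves the functions which are quadratic in $E$ and smooth in $(p,\eps)$, and an expansion like \eqref{Mexp} holds for each such function. Thus the terms of order $\eps^2$ add up under composition. Fixing a small $\eps$, we obtain $c>0$ such that
$$
\Mcal\Phi\ge\Phi+c|E|^2\quad\text{for }|p|\le L_0 .
$$
The function $\Phi_+=\max(\Phi,0)$ equals $\Phi$ for $|p|\le L_0$ and vanishes for $|p|\ge L_0$. So it satisfies the same inequality. Let $\Psi=\Phi_+^{q/2}$, which belongs to $\mathcal C_q$. As $q\to2$, it tends to $\Phi_+$ uniformly on bounded sets. Hence, for $q$ close to $2$, we have $\Mcal\Psi\ge\Psi+\frac c2|E|^q\ge\rho\Psi$ on $|p|\le L_0$ with some $\rho>1$. For $|p|\ge L_0$ the inequality holds since $\Psi=0$.
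\end{proof}

\subsection{Typical Lipschitz inclusions}

Fix $L\ge L_0+3$, and let $\mathbb D$ be the open unit ball of $\R^{d-1}$. Consider the ball of radius $10L$ in $\R^d$ whose highest point is the origin, and let $\zeta_0$ be the function whose graph is its upper cap over $\overline{\mathbb D}$. Let $\Xcal$ be the set of $L$-Lipschitz functions $\zeta$ on $\overline{\mathbb D}$ with $\zeta=\zeta_0$ on $\p\mathbb D$. It is a complete metric space for the uniform distance. Replacing the cap by the graph of $\zeta$, we obtain a Lipschitz domain $\Omega_\zeta$.

Let $\Xcal^\infty$ consist of those $\zeta$ for which $\zeta-\zeta_0\in C_c^\infty(\mathbb D)$ and $\max|\nabla\zeta|<L$. It is dense in $\Xcal$. To see this, multiply $\zeta-\zeta_0$ by a number slightly less than $1$, truncate its small values, and mollify.

Let $u$ be the solution to \eqref{main} for $\Omega_\zeta$ and the loading $h$. Its \emph{Cauchy data} on the graph are the distributions on $\mathbb D$ given by
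$$
\xi_{\zeta,h}:=\Big(\nabla_{x'}\big(u(x',\zeta(x'))\big),\ \C_-e(u)(-\nabla\zeta,1)^T\Big).
$$
The traction is understood weakly: its action on $v\in C_c^\infty(\mathbb D)^d$ is $\int_{\Omega_\zeta}\C_-e(u):\nabla(\chi(x_d)v(x'))$, where $\chi\in C_c^\infty(-3L,3L)$ equals $1$ on $[-2L,2L]$.

For $\zeta\in\Xcal^\infty$, let $E_{\zeta,h}(x')$ be the limit of $e(u)$ at $(x',\zeta(x'))$ from inside. The tangential strain and the traction determine the strain, so
\begin{equation}\label{Exi}
|E_{\zeta,h}|\le C|\xi_{\zeta,h}|,
\end{equation}
where $C$ depends only on $L$ and the materials.

Fix a ball $\mathbb D'$ with closure in $\mathbb D$ and a finite dimensional space of loadings which is invariant under rotations about the center of $\Omega_{\zeta_0}$. Let $\Sigma$ be the unit sphere of a complement of the rigid motions in this space. For $\zeta\in\Xcal^\infty$ we put
$$
\mathcal I(\zeta,h;\Theta):=\int_{\mathbb D'}\Theta(\nabla\zeta,E_{\zeta,h})\,dx' .
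$$
The following lemma, proved in Appendix \ref{app:B}, says that $\Mcal_{\omega,a}$ can be realized by a fine corrugation.

\begin{lemma}\label{lem:corr}
Let $\zeta\in\Xcal^\infty$, $\Theta\in\mathcal C_q$ and $\eta>0$, and let $(\omega,a)$ be admissible. There is $\tilde\zeta\in\Xcal^\infty$ such that $|\tilde\zeta-\zeta|<\eta$ and
$$
\mathcal I(\tilde\zeta,h;\Theta)\ge\mathcal I(\zeta,h;\Mcal_{\omega,a}\Theta)-\eta\quad\text{for all }h\in\Sigma .
$$
\end{lemma}

We also need a strain to start from.

\begin{lemma}\label{lem:seed}
The functions $\zeta\in\Xcal^\infty$ with $\min_{h\in\Sigma}\mathcal I(\zeta,h;\Psi)>0$ are dense in $\Xcal$.
\end{lemma}

\begin{proof}
Let $\zeta\in\Xcal^\infty$. We compose it with a smooth radial map which collapses a tiny ball $\mathbb D''\subset\mathbb D'$ to its center, is the identity outside a small neighborhood of $\mathbb D''$, and has Lipschitz constant close to $1$. So we may assume that $\zeta$ is constant on $\mathbb D''$.

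Let $\zeta_t=(1-t)\zeta+t\zeta_0$, and let $\Gamma(t)$ be the determinant of the quadratic form $h\mapsto\int_{\mathbb D''}|E_{\zeta_t,h}|^2dx'$ on the span of $\Sigma$. As in subsection \ref{sec:cell}, a change of variables shows that $\Gamma$ is analytic on $[0,1]$.

We claim that $\Gamma(1)\ne0$. For the ball, the boundary strains generated by our space of loadings form a finite dimensional space invariant under rotations. So they are real analytic on the sphere. If one of them vanishes on an open set, it vanishes identically. Then the traction is zero and $u$ is a rigid motion in the ball. By unique continuation from Cauchy data, $u$ is the same rigid motion outside. Thus the polynomial $e(h)$ is square integrable on $\R^d$, and $h$ is a rigid motion. This proves the claim.

It follows that $\Gamma(t)\ne0$ for all small $t>0$. For such $t$ we also have $|\nabla\zeta_t|<L_0$ on $\mathbb D''$, and hence $\mathcal I(\zeta_t,h;\Psi)>0$ for every $h\in\Sigma$.
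\end{proof}

\begin{theorem}\label{thm:generic}
Suppose that $(K_+-K_-)(\mu_+-\mu_-)<0$. There are $q\in(1,2)$ and $L_0$, depending only on the materials and $d$, such that for every $L\ge L_0+3$ the space $\Xcal$ contains a dense $G_\delta$ set of functions $\zeta$ with the following property. For every loading $h$ which is not a rigid motion and every ball $\mathbb D'\subset\mathbb D$,
$$
\xi_{\zeta,h}\notin L^q(\mathbb D').
$$
\end{theorem}

\begin{proof}
Let $q$ be as in Proposition \ref{prop:amplify}. Fix $\mathbb D'$ and $\Sigma$ as above, and for $M>0$ let
$$
\mathcal O:=\big\{\zeta\in\Xcal:\ \|\xi_{\zeta,h}\|_{L^q(\mathbb D')}>M\ \text{ for all }h\in\Sigma\big\},
$$
where the norm is infinite if $\xi_{\zeta,h}\notin L^q(\mathbb D')$.

The set $\mathcal O$ is open. Indeed, let $\zeta_i\to\zeta$ in $\Xcal$ and $h_i\to h$. The coefficients converge boundedly almost everywhere, so the energy estimate shows that the solutions, suitably normalized, converge in $H^1_{\rm loc}$. Then $u_i(x',\zeta_i(x'))\to u(x',\zeta(x'))$ in $L^2(\mathbb D)$, and $\xi_{\zeta_i,h_i}\to\xi_{\zeta,h}$ as distributions. So the $L^q$ norm is lower semi-continuous in $(\zeta,h)$, and openness follows from the compactness of $\Sigma$.

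The set $\mathcal O$ is dense. Indeed, let $\zeta$ be as in Lemma \ref{lem:seed}, and let $N\geq1$. We apply Lemma \ref{lem:corr} $NJ$ times, once for each factor of $\Mcal^N$ from left to right, taking for $\Theta$ the product of the remaining factors applied to $\Psi$. We obtain $\tilde\zeta\in\Xcal^\infty$, as close to $\zeta$ as we wish, such that
$$
\mathcal I(\tilde\zeta,h;\Psi)\ge\mathcal I(\zeta,h;\Mcal^N\Psi)-1\ge\rho^N\mathcal I(\zeta,h;\Psi)-1\quad\text{for all }h\in\Sigma .
$$
By \eqref{Exi}, the left-hand side is at most $C\|\xi_{\tilde\zeta,h}\|_{L^q(\mathbb D')}^q$, with $C$ independent of $N$. So $\tilde\zeta\in\mathcal O$ if $N$ is large.

We now let $M$ run over the positive integers, $\mathbb D'$ over the balls with rational center and radius whose closure lies in $\mathbb D$, and the space of loadings over those of degree at most $1,2,\dots$. By Baire's theorem the intersection of the sets $\mathcal O$ is a dense $G_\delta$ set. Adding a rigid motion to $h$ changes $\xi_{\zeta,h}$ by a bounded function, so this set has the required property.
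\end{proof}

\begin{theorem}\label{thm:iff}
Let $d=2$ or $3$, and let $\mu_\pm$ and $K_\pm$ be positive. The following are equivalent.
\begin{itemize}
\item[\rm(i)] $(K_+-K_-)(\mu_+-\mu_-)\ge0$.
\item[\rm(ii)] $\BT$ is a Fredholm operator for every bounded Lipschitz domain with connected boundary.
\item[\rm(iii)] For every such domain and every uniform loading, the solution to \eqref{main} has its trace in $H^1(\p\Omega)^d$ and its traction in $L^2(\p\Omega)^d$.
\end{itemize}
If {\rm(i)} holds, then $\BT$ is invertible, after a suitable dilation when $d=2$. If {\rm(i)} fails, then there is a domain for which the range of $\BT$ has infinite codimension.
\end{theorem}

\begin{proof}
If (i) holds, then Theorem \ref{thm:ordered} gives (ii) and the invertibility. Since (iii) is invariant under dilations, it follows from \eqref{ansatz}.

If (i) fails, let $\Omega=\Omega_\zeta$ with $\zeta$ as in Theorem \ref{thm:generic}. Then (iii) fails for every nonzero uniform loading. We saw in the proof of Theorem \ref{thm:ordered} that a solution to $\BT(\varphi,\psi)=(h,\C_+e(h)n)$ yields the solution to \eqref{main}, whose Cauchy data are then in $L^2$. So $(h,\C_+e(h)n)$ is not in the range of $\BT$ unless $h$ is a rigid motion. The loadings form a space of infinite dimension, and hence the range has infinite codimension.
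\end{proof}

\appendix

\section{Derivation of the first order response}\label{app:A}

In this appendix we prove Lemma \ref{lem:response}. Let $P_\pm$ be the projections onto positive and negative frequencies, and let $\Hcal=-i(P_+-P_-)$ be the Hilbert transform, so that $\Hcal\cos=\sin$.

Consider one material, and a periodic solution $w(x,y)$ in a half space whose gradient is square integrable over a period. On $y=0$ put
$$
X(w)=\p_x(w_k+iw_n),\qquad Y(w)=\sigma_{nn}(w)-i\sigma_{kn}(w).
$$
Both have mean zero. With $m$ and $\kappa$ as in \eqref{constants}, we have
\begin{equation}\label{half}
P_\pm(X-\kappa mY)=0,\qquad P_\mp(X+mY)=0\qquad\text{for solutions in }\{\pm y>0\}.
\end{equation}
This agrees with the decomposition of \cite{AJKKY} on a line. There, in complex notation, the NP operator of the lower half plane is $-k_0(P_+-P_-)$ and $\p_x\BS$ is $m(\frac12+k_0)\Hcal$, while $\kappa=(\frac12+k_0)/(\frac12-k_0)$. We check \eqref{half} directly. By \cite{Musk}, with $z=x+iy$,
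$$
2\mu(w_k+iw_n)=\kappa\phi(z)-(z-\bar z)\overline{\phi'(z)}-\overline{\chi(z)},
$$
where $\phi$ and $\chi$ are holomorphic, periodic and bounded in the half plane. On $y=0$ we have $X=m(\kappa\phi'-\overline{\chi'})$ and $Y=\phi'+\overline{\chi'}$. So $X+mY$ is a multiple of $\phi'$, and $X-\kappa mY$ is a multiple of $\overline{\chi'}$. This gives \eqref{half}.

Now let $f=\eps\sin x$. On each side of the interface, the solution to \eqref{cell} is the linear function given by $u^0$ on that side, plus $\eps w^\pm$, plus higher order terms. Here $w^\pm$ solve the Lam\'e systems in $\{\pm y>0\}$. The unit tangent and normal are $k_f=k+\eps n\cos x$ and $n_f=n-\eps k\cos x$, up to $O(\eps^2)$. The quantities
$$
X=(k_f+in_f)\cdot(\nabla u)k_f,\qquad Y=(n_f-ik_f)\cdot\sigma n_f
$$
are continuous across the interface, and $\operatorname{Re}X=\tau$, $Y=t-is$. Put $b_\pm=\mu_\pm(E^\pm_{kk}-E^\pm_{nn})$. Differentiating in $\eps$ on either side, we obtain
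$$
\dot X=-2im_\pm(b_\pm+is)\cos x+X(w^\pm),\qquad \dot Y=2i(b_\pm+is)\cos x+Y(w^\pm).
$$
We eliminate $w^\pm$ by \eqref{half}, and find
$$
P_\pm(\dot X+m_\mp\dot Y)=0,\qquad P_\pm(\dot X-\kappa_\pm m_\pm\dot Y)=-i(1+\kappa_\pm)m_\pm(b_\pm+is)e^{\pm ix}.
$$
Since $\beta_\pm=c_\pm b_\pm$, it follows that
\begin{align*}
\dot Y&=i(\beta_++ic_+s)e^{ix}+i(\beta_-+ic_-s)e^{-ix},\\
\dot X&=-im_-(\beta_++ic_+s)e^{ix}-im_+(\beta_-+ic_-s)e^{-ix}.
\end{align*}
Taking real and imaginary parts, we obtain \eqref{response}.

If $d=3$, then $\dot\tau_0=0$ because $w$ does not depend on the coordinate along $j$. The components $w_j^\pm$ are harmonic, so $\p_yw_j^\pm=\mp\Hcal\p_xw_j^\pm$ on $y=0$. The quantities $\tau_3$ and $s_3$ are continuous across the interface, and
$$
\dot\tau_3=\mu_\pm^{-1}s_3\cos x+\p_xw_j^\pm,\qquad \dot s_3=-\mu_\pm\tau_3\cos x+\mu_\pm\p_yw_j^\pm .
$$
Therefore $\dot s_3=-\mu_\pm\tau_3\cos x\mp\mu_\pm\Hcal\dot\tau_3\pm s_3\sin x$. Solving these two equations, we obtain \eqref{antiplane}. \qed

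\section{Proof of the corrugation lemma}\label{app:B}

We prove Lemma \ref{lem:corr} by periodic unfolding (see \cite{CDG}). We may assume that $\omega$ is the first coordinate vector $e_1$. Choose $\chi\in C_c^\infty(\mathbb D)$ with $0\le\chi\le1$ and $\chi=1$ near $\overline{\mathbb D'}$, and put
$$
\zeta_\delta(x')=\zeta(x')+\delta\,\chi(x')\,a(\nabla\zeta(x'))\sin(x_1/\delta).
$$
Where $|\nabla\zeta|\ge L_0+1$ the function is unchanged. Elsewhere $|\nabla\zeta_\delta|\le L_0+2+O(\delta)$. So $\zeta_\delta\in\Xcal^\infty$ for small $\delta$. Since $\Sigma$ is compact, it suffices to prove that
\begin{equation}\label{liminf}
\liminf\mathcal I(\zeta_\delta,h_\delta;\Theta)\ge\mathcal I(\zeta,h;\Mcal_{\omega,a}\Theta)
\end{equation}
along any sequence $\delta\to0$ with $h_\delta\to h$ in $\Sigma$.

Let $u_\delta$ and $v_\delta$ be the solutions with loading $h_\delta$ for $\Omega_{\zeta_\delta}$ and $\Omega_\zeta$, respectively. The gradients $\nabla v_\delta$ converge uniformly near the interface, on each side, to the gradient of the solution with loading $h$. The two domains differ by a set of measure $O(\delta)$. So the energy estimate gives
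\begin{equation}\label{energy}
\|\nabla(u_\delta-v_\delta)\|_{L^2(\R^d)}^2\le C\delta .
\end{equation}

For $x'\in\mathbb D'$, let $x'_\delta\in2\pi\delta\mathbb Z^{d-1}$ be the point with $x'\in x'_\delta+\delta\Box$, where $\Box=[0,2\pi)^{d-1}$. Write $p=\nabla\zeta(x')$. For $Y\in\R^d$ define
$$
G_\delta(x',Y)=\nabla u_\delta\big((x'_\delta,\zeta(x'_\delta))+\delta Y\big),
$$
and define $G^0_\delta$ in the same way from $v_\delta$. As $\delta\to0$, $G_\delta^0$ converges almost everywhere, and boundedly for bounded $Y$, to the gradient $G^0(x',\cdot)$ of a piecewise linear solution. Its interface is $Y_d=p\cdot Y'$, and its lower strain is $E_{\zeta,h}(x')$. In the variable $Y$, the boundary of $\Omega_{\zeta_\delta}$ is the graph of a function $\phi_\delta(x',\cdot)$. Uniformly in $x'$, this function converges locally, with all derivatives, to
\begin{equation}\label{limitgraph}
p\cdot Y'+a(p)\sin Y_1 .
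\end{equation}

Let $W_\delta=G_\delta-G^0_\delta$. By \eqref{energy},
$$
\int_{\mathbb D'}\int_{\Box\times\R}|W_\delta|^2\,dY\,dx'\le C\delta^{-1}\|\nabla(u_\delta-v_\delta)\|_{L^2}^2\le C,
$$
and the same holds for the lattice translates of $\Box$. So a subsequence converges weakly, locally in $Y$, to a function $W$ which is square integrable on $\mathbb D'\times\Box\times\R$. Passing to the limit in
$$
W_\delta(x'+2\pi\delta e_i,Y)=W_\delta\big(x',Y+2\pi(e_i,p_i)+O(\delta)\big),
$$
we see that $W(x',\cdot)$ has the periods $2\pi(e_i,p_i)$, $i<d$. It is curl free, and so it is a gradient. The increments of its potential over these periods are constants, which vanish by square integrability.

The coefficients converge boundedly almost everywhere. Hence, for almost every $x'$, $G^0+W$ is the gradient of a solution for the interface \eqref{limitgraph}. The energy argument of subsection \ref{sec:cell} gives uniqueness in this periodic class as well. So $W(x',\cdot)$ is the gradient of the solution $w$ to the cell problem for \eqref{model}.

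It remains to pass to the traces. The local regularity estimate \cite[Theorem 4.20]{McL} holds uniformly for the interfaces $\phi_\delta(x',\cdot)$. It shows that $G_\delta(x',Y',\phi_\delta(x',Y')+r)$ is bounded in $L^2(\mathbb D';H^1(\Box\times(-1,0)))$. So it converges weakly in this space, and its trace on $r=0$ converges weakly in $L^2(\mathbb D'\times\Box)$. Taking symmetric parts, we obtain
$$
E_{\zeta_\delta,h_\delta}(x'_\delta+\delta Y')\rightharpoonup U(p,a(p),\omega;Y_1)\,E_{\zeta,h}(x')\quad\text{in }L^2(\mathbb D'\times\Box).
$$
Moreover, $\nabla\zeta_\delta(x'_\delta+\delta Y')\to p+a(p)\omega\cos Y_1$ uniformly. If $\mathbb D''$ is a ball with closure in $\mathbb D'$, then for small $\delta$ the positivity of $\Theta$ gives
$$
\mathcal I(\zeta_\delta,h_\delta;\Theta)\ge\frac1{|\Box|}\int_{\mathbb D''}\int_\Box\Theta(\nabla\zeta_\delta,E_{\zeta_\delta,h_\delta})(x'_\delta+\delta Y')\,dY'dx' .
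$$
Since $\Theta$ is continuous and homogeneous of degree $q\le2$ in $E$, we may replace its first argument by the uniform limit, with an error tending to zero. Since $\Theta$ is convex in $E$, the resulting integral is weakly lower semi-continuous. So the lower limit of the right-hand side is at least $\int_{\mathbb D''}\Mcal_{\omega,a}\Theta(\nabla\zeta,E_{\zeta,h})\,dx'$. Letting $\mathbb D''$ increase to $\mathbb D'$, we obtain \eqref{liminf}. \qed

\end{document}
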